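\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,a4,amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dra}{\dashrightarrow}
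\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title[Regularization beyond Property FW]{Regularization of birational actions beyond Property FW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We regularize birational actions under a hypothesis strictly weaker than Property FW. As a consequence, every birational action of an irreducible higher rank lattice over local fields is regularizable, even when the lattice acts properly on a product of trees. We also exhibit an infinite finitely generated subgroup of $\Bir(\mathbb{P}^3)$ with no nontrivial finite quotient.
\end{abstract}
\maketitle

\section{Results and context}

Let $\bfk$ be an arbitrary field. As in \cite{Co}, a {\bf prevariety} is a $\bfk$-scheme locally of finite type, and a {\bf variety} is a separated quasi-compact prevariety; nilpotents are allowed. A birational action $G\to\Bir(X)$ on an irreducible variety is {\bf regularizable} if some birational transformation $X\dra Y$ to an irreducible variety conjugates it to an action by automorphisms.

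Cornulier \cite{Co} and Lonjou--Urech \cite{LU}, answering a question from \cite{CC}, proved that all birational actions of groups with Property FW are regularizable. This hypothesis can be phrased as follows (Lemma \ref{split}). A subgroup $H$ of $G$ is {\bf coforked} if $G/H$ has an infinite subset $A$, with infinite complement, such that $A\triangle gA$ is finite for all $g\in G$. A group has {\bf uncountable cofinality} if it is not the union of an increasing sequence of proper subgroups; this holds for finitely generated groups. Then $G$ has Property FW if and only if it has uncountable cofinality and no coforked subgroup.

We show that only coforked subgroups of a special kind can obstruct regularization. Recall that a subgroup is {\bf separable} if it is an intersection of finite index subgroups. Given a finite subset $S\subset G$ and $\eps>0$, say that a subgroup $\Lambda$ is {\bf $(S,\eps)$-coamenable} in $G$ if some probability measure $p$ on $G/\Lambda$ satisfies $\|sp-p\|_1\le\eps$ for all $s\in S$.

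\begin{defn}\label{d_as}
A subgroup $H$ of $G$ is {\bf amenably separable} if for all finite subsets $S\subset G$, $T\subset H$ and every $\eps>0$, there is a finitely generated subgroup $\Lambda$ of $G$ such that
\begin{enumerate}
\item $H\cap\Lambda$ is separable in $\Lambda$;
\item $\Lambda$ is $(S,\eps)$-coamenable in $G$;
\item $H\cap\Lambda$ is $(T,\eps)$-coamenable in $H$.
\end{enumerate}
\end{defn}

Separable subgroups are amenably separable: take $\Lambda=\langle S\cup T\rangle$.

\begin{thm}\label{main}
Let $G$ be a group of uncountable cofinality in which no coforked subgroup is amenably separable. Then every birational action of $G$ on an irreducible variety is regularizable.
\end{thm}

This contains the theorem of \cite{Co,LU}. We check that its hypothesis holds for all higher rank $\cS$-arithmetic groups (as defined in \S\ref{s_arith}), and deduce the following.

\begin{thm}\label{lattices}
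Let $\bG_1,\dots,\bG_n$ be connected, almost simple, isotropic algebraic groups over local fields $K_1,\dots,K_n$ of any characteristic, with $\sum_j\mathrm{rank}_{K_j}\bG_j\ge2$. Let $\Gamma$ be an irreducible lattice in $\prod_j\bG_j(K_j)$. Then every birational action of $\Gamma$ on an irreducible variety, of any dimension and over any field, is regularizable.
\end{thm}

For lattices in semisimple Lie groups, Property FW was conjectured in \cite{CoL}, and proved there when some factor has Property~T. Zhao \cite{Zh} regularized their actions on complex surfaces without it. The conjecture has very recently been deduced from a spectral gap theorem \cite{SG}, so the archimedean case of Theorem \ref{lattices} also follows from \cite{SG} and \cite{Co,LU}.

No such deduction is possible when some factor is non-archimedean of rank one, because $\Gamma$ then acts on a tree with unbounded orbits and fails to have Property FW. This case is the point of Theorem \ref{lattices}. It includes $\SL_2(\Z[1/p])$ and $\SL_2(\F_q[t,t^{-1}])$. It also includes the irreducible lattices in $\PGL_2(\Q_p)\times\PGL_2(\Q_\ell)$, which act properly and cocompactly on CAT(0) square complexes, and so have no infinite subgroup with Property FW.

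One would like to delete the word ``amenably'' from Theorem \ref{main}. The resulting statement is false, because of the next example.

\begin{thm}\label{example}
Over any field, the subgroup of $\Bir(\mathbb{P}^3)$ generated by the three transformations mapping $(x,y,z)$ to
\[(y,z,x),\qquad (xy,y,z),\qquad (x+1,y,z)\]
has no nontrivial finite quotient. In particular, it has no separable coforked subgroup, and its action is not regularizable.
\end{thm}

Cantat has asked whether finitely generated subgroups of Cremona groups are residually finite (see \cite{Ca,CoS}); we know of no earlier counterexample.

Theorem \ref{main} is proved in \S\S\ref{s_concepts}--\ref{s_proof}. The induction on dimension is that of \cite{Co}. The new ingredient is a count of points over finite fields, which shows that the stabilizers met in the induction are amenably separable. Theorem \ref{lattices} needs two more steps: we describe the coforked subgroups of an arithmetic group (\S\S\ref{s_arith}--\ref{s_harm}), and then show that none of them is amenably separable (\S\ref{s_lat}). The results of \cite{SG} are not used. Theorem \ref{example} is proved in \S\ref{s_ex}, which can be read on its own.

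\begin{rem}
The rank assumption cannot be dropped from Theorem \ref{lattices}: a free lattice of rank $\ge3$ in $\SL_2(\R)$ or $\SL_2(\Q_p)$ maps onto the group of Theorem \ref{example}. On the other hand, we do not claim that the hypothesis of Theorem \ref{main} is necessary.
\end{rem}

\section{Main concepts, and a reformulation}\label{s_concepts}

A subset $A$ of a $G$-set is {\bf commensurated} if $A\triangle gA$ is finite for all $g\in G$, and {\bf transfixed} if $A\triangle A'$ is finite for some invariant subset $A'$. {\bf Property FW} means that all commensurated subsets of $G$-sets are transfixed. The following is known \cite{CFW}; we include the short proof.

\begin{lem}\label{split}
Let $G$ have uncountable cofinality, and let $A$ be a commensurated, non-transfixed subset of a $G$-set. Then some orbit has infinite intersection with both $A$ and its complement. Moreover, a group has Property FW if and only if it has uncountable cofinality and no coforked subgroup.
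\end{lem}
\begin{proof}
Suppose that infinitely many orbits $O_1,O_2,\dots$ meet both $A$ and its complement. Let $G_r$ be the set of elements preserving $A\cap O_s$ for all $s\ge r$. These are proper subgroups increasing to $G$, which is excluded. So there are finitely many such orbits. If $A$ were finite or cofinite in each of them, it would be transfixed.

This also proves the ``if'' part of the last assertion. Conversely, Property FW clearly rules out coforked subgroups. And if proper subgroups $G_r$ increase to $G$, the set of base points in $\bigsqcup_r G/G_r$ is commensurated and not transfixed.
\end{proof}

We take the following construction from \cite[\S2]{Co}. Given a birational action of $G$ on an irreducible variety $X$, copies of $X$ indexed by $G$ can be glued into an irreducible prevariety $\hat X$. It contains $X$ as a dense open subset, and $G$ acts on it by automorphisms inducing the given birational action. In general $\hat X$ is neither separated nor quasi-compact. Theorem \ref{main} is thus the case $W=\hat X$ of the next statement.

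\begin{thm}\label{core}
Let $G$ be as in Theorem \ref{main}, acting by automorphisms on an irreducible prevariety $W$. Then some nonempty $G$-invariant open subset of $W$ is a variety.
\end{thm}

Points are scheme-theoretic, and the {\bf dimension} of a point is the transcendence degree of its residue field over $\bfk$. For a subset $Y$ of a prevariety, we write $Y_i$, $Y_{>i}$, $Y_{\ge i}$ for the sets of its points of dimension $i$, $>i$, $\ge i$. We shall use the following observation twice. If $Y\subset W$ is quasi-compact and open, and $Y_{>i}$ is $G$-invariant, then each $Y\sm g^{-1}Y$ is a closed subset of $Y$ of dimension $\le i$. In particular, $Y_i$ is commensurated.

\section{The main step: counting points}\label{s_count}

Point counting on birational actions was used in \cite{CoS} to prove soficity, and in \cite{CX} to find finite orbits of groups with Property~T. Here the count takes place at the scale $q^i$ of the exceptional loci, instead of the scale $q^{\dim X}$ of the whole variety. The use of finite quotients of local rings goes back to Bass and Lubotzky \cite{BL}.

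\begin{prop}\label{count}
Assume that $\bfk$ is algebraically closed. Let a group $G$ act on a prevariety $W$, and let $Y$ be a quasi-compact open subset such that $Y_{>i}$ is $G$-invariant. Let $\xi\in Y_i$ be such that $G\xi\cap Y$ is infinite. Then the stabilizer $H$ of $\xi$ is amenably separable.
\end{prop}
\begin{proof}
Fix finite symmetric subsets $S\subset G$, $T\subset H$ and $\eps>0$. For $g\in G$ put $U_g=Y\cap g^{-1}Y$. Then $g$ induces an isomorphism $U_g\to U_{g^{-1}}$, and $Y\sm U_g$ has dimension $\le i$. Let $c$ be the sum, over $s\in S$, of the numbers of irreducible components of $Y\sm U_s$. Choose an integer $N>2c/\eps$ and elements $g_1,\dots,g_N$ such that the $g_l\xi$ are distinct points of $Y$. Let $\Sigma$ be a finite symmetric subset of $G$ containing $S$, $T$ and the $g_l$.

Let $Z$ be the reduced closure of $\xi$ in $Y$, so that $t(Z\cap U_t)\subset Z$ for $t\in T$. Choose a dense open subset $Z^\circ\subset Z$, contained in every $U_t$ ($t\in T$) and every $U_{g_l}$, such that the $g_lZ^\circ$ are pairwise disjoint.

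These finitely many data descend to a finitely generated subring $R$ of $\bfk$ \cite[\S8]{EGA}. We get an $R$-scheme of finite type $\cY$, subschemes $\cU_g$, $\cZ$, $\cZ^\circ$, and isomorphisms $g:\cU_g\to\cU_{g^{-1}}$ for $g\in\Sigma$, those attached to $g$ and $g^{-1}$ being mutually inverse. After inverting a nonzero element of $R$, we can assume by generic flatness and constructibility \cite[\S9]{EGA} that:
\begin{itemize}
\item the above inclusions and disjointness hold over $R$;
\item $\cZ$ is integral, its geometric fibres are irreducible of dimension $i$, and those of $\cZ\sm\cZ^\circ$ have dimension $<i$;
\item for $s\in S$, the geometric fibres of $\cY\sm\cU_s$ have dimension $\le i$, and as many irreducible components as $Y\sm U_s$.
\end{itemize}
Fix a maximal ideal of $R$, and let $\F_q$ range over the finite extensions of its residue field. By the Lang--Weil estimates \cite{LW}, as $q\to\infty$,
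\begin{gather*}
|\cZ^\circ(\F_q)|=(1+o(1))q^i,\qquad |(\cZ\sm\cZ^\circ)(\F_q)|=o(q^i),\\
\sum_{s\in S}|(\cY\sm\cU_s)(\F_q)|\le(c+o(1))q^i.
\end{gather*}

Consider the finite graph with vertex set $\cY(\F_q)$ and an edge labelled $g$ from $x$ to $gx$ whenever $g\in\Sigma$ and $x\in\cU_g(\F_q)$. Call a connected component $C$ {\bf bad} if $\sum_{s\in S}|C\sm\cU_s(\F_q)|>\eps|C|$. Since the $g_l\cZ^\circ$ are disjoint, every component satisfies $|C|\ge N|C\cap\cZ^\circ(\F_q)|$. So the number of points of $\cZ^\circ(\F_q)$ in bad components is at most
\[\frac1N\sum_{C\text{ bad}}|C|\le\frac{(c+o(1))q^i}{N\eps}\le\Big(\frac12+o(1)\Big)q^i.\]
Consider also the subgraph with vertex set $\cZ(\F_q)$ and labels in $T$. Call a component $C'$ of this subgraph bad if $\sum_{t\in T}|C'\sm\cU_t(\F_q)|>\eps|C'|$. Since $\cZ^\circ\subset\cU_t$, these bad components contain $o(q^i)$ points in all. Hence, for $q$ large, there is $x\in\cZ^\circ(\F_q)$ such that neither its component $C$ in the graph nor its component $C'$ in the subgraph is bad.

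Let $\Pi$ be the fundamental group of $C$ at $x$. Multiplying labels gives a homomorphism $\Pi\to G$; let $\Lambda$ be its image, which is finitely generated. For $y\in C$, the product $w_y\in G$ of the labels along a path from $x$ to $y$ is well defined in $G/\Lambda$, and $w_{sy}\Lambda=sw_y\Lambda$ if $y\in\cU_s(\F_q)$. So the image $p$ of the uniform measure on $C$ satisfies $\|sp-p\|_1\le2\eps$ for $s\in S$. Likewise $C'$ maps into $H\Lambda/\Lambda=H/(H\cap\Lambda)$, and this shows that $H\cap\Lambda$ is $(T,2\eps)$-coamenable in $H$.

It remains to see that $H\cap\Lambda$ is separable in $\Lambda$. Each $w\in\Pi$ defines an isomorphism between neighbourhoods of $x$ in $\cY$, fixing $x$. So $\Pi$ acts on the local ring $(\cO,\mathfrak m)$ of $\cY$ at $x$. The generic point $\xi_0$ of $\cZ$ is the image of $\xi$, and corresponds to a prime ideal $\mathfrak p\subset\cO$. Since $\xi$ is the only point of dimension $i$ of $Z$, an element of $\Pi$ fixes $\xi_0$ if and only if its image in $G$ fixes $\xi$. Thus the inverse image of $H$ in $\Pi$ is the stabilizer of $\mathfrak p$. By Krull's intersection theorem, this is the intersection of the stabilizers of the ideals $\mathfrak p+\mathfrak m^r$. These have finite index, because the rings $\cO/\mathfrak m^r$ are finite. They contain the kernel of $\Pi\to\Lambda$, and the conclusion follows.
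\end{proof}

\section{The proof of the criterion}\label{s_proof}

\begin{proof}[Proof of Theorem \ref{core}]
Let $d=\dim W$. By descending induction on $i\le d$, we construct a nonempty quasi-compact open subset $Y$ such that $Y_{\ge i}$ is $G$-invariant. For $i=d$ any nonempty affine open subset will do. So let $i<d$, and assume that $Y_{>i}$ is invariant.

We claim that the commensurated subset $Y_i$ of $W_i$ is transfixed. Otherwise, by Lemma \ref{split}, there is $\xi\in Y_i$ such that $G\xi\cap Y$ and $G\xi\sm Y$ are both infinite. Let $\bar W$ and $\bar Y$ be obtained by extending scalars to an algebraic closure of $\bfk$, and let $\bar\xi$ be a point above $\xi$. The projection $\bar W\to W$ preserves dimensions of points, so $\bar Y_{>i}$ is invariant and $\bar Y_i$ is commensurated. The sets $G\bar\xi\cap\bar Y$ and $G\bar\xi\sm\bar Y$ are infinite, so the stabilizer of $\bar\xi$ is coforked. By Proposition \ref{count} it is amenably separable, contrary to our hypothesis.

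Thus there is an invariant subset $A\subset W_i$ with $A\triangle Y_i$ finite. Replacing $A$ with $A\cap GY$, we can assume that $A\subset GY$. Let $Y'$ be the union of $Y$ and finitely many translates of $Y$ covering $A\sm Y$. Then $Y'_{>i}=Y_{>i}$, and $Y'_i$ is the union of $A$ and finitely many other points. Removing the closures of these points from $Y'$, we obtain a quasi-compact open subset $Y''$ with $Y''_{\ge i}=Y_{>i}\cup A$. This completes the induction.

For $i=0$ we get a nonempty invariant quasi-compact open subset $Y$. The diagonal $D\subset Y\times Y$ is locally closed and irreducible of dimension $d$, so $\overline D\sm D$ has dimension $<d$. The closure of the first projection of $\overline D\sm D$ is therefore a proper invariant closed subset of $Y$. Its complement $U$ is separated, because $\overline D\cap(U\times U)=D\cap(U\times U)$.
\end{proof}

\section{Arithmetic groups: two general lemmas}\label{s_arith}

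Let $K$ be a global field, and $\bG\subset\SL_N$ a simply connected, absolutely almost simple $K$-group. Let $\cS$ be a finite set of places, containing the archimedean ones, with $\sum_{v\in\cS}\mathrm{rank}_{K_v}\bG\ge2$. By a {\bf higher rank $\cS$-arithmetic group} we mean a finite index subgroup $\Gamma$ of $\bG(K)\cap\SL_N(\cO_\cS)$. Let $L_j=\bG(K_j)$, $1\le j\le n$, be the noncompact groups among the $\bG(K_v)$, $v\in\cS$. Write $L=\prod_jL_j$, with projections $\pr_j$, and $L'_j=\prod_{i\ne j}L_i$.

\begin{thm}\label{coforked}
Let $H$ be a coforked subgroup of $\Gamma$. Then $n\ge2$, and there are a non-archimedean factor $L_j$ of rank one and a compact open subgroup $M\subset L_j$ such that $H$ is a finite index subgroup of $\Gamma\cap\pr_j^{-1}(M)$.
\end{thm}

When all factors are archimedean, this says that $\Gamma$ has Property FW, which is the result of \cite{SG} quoted above. See \cite{CoL} for the case where some factor has Property~T. If $n=1$, then $\Gamma$ has Property~T, hence Property FW, and there is nothing to prove. So assume that $n\ge2$. We use the following classical facts.
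\begin{itemize}
\item[(a)] $\Gamma$ is a finitely generated lattice in $L$. Each $\pr_j$ is injective on $\Gamma$, with dense image (strong approximation). If $\Gamma$ is not cocompact, then $\bG$ is $K$-isotropic, so $L=\prod_{v\in\cS}\bG(K_v)$. See \cite{Ma}.
\item[(b)] $L_j$ is compactly generated, unimodular and non-amenable. Its centre is finite and contains every proper normal subgroup \cite[Ch.~I]{Ma}. If $K_j$ is archimedean, $L_j$ is connected; otherwise its proper open subgroups are compact \cite{Pr}.
\item[(c)] A non-discrete closed subgroup of finite covolume in $L_j$ is equal to $L_j$ \cite[Ch.~II, \S5]{Ma}.
\item[(d)] The word length of $\Gamma$ is bounded by a multiple of the word length of $L$ \cite{LMR}.
\end{itemize}

The first lemma is a standard form of Furstenberg's lemma.

\begin{lem}\label{furst}
Let $V$ be a finite-dimensional rational representation of $\bG$ over $K_j$. Every $L_j$-invariant probability measure on the compact space of subspaces of $V$ is supported on invariant subspaces.
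\end{lem}
\begin{proof}
Let $t=\lambda(z)$, where $\lambda$ is a nontrivial $K_j$-cocharacter and $|z|>1$. On exterior powers of $V$, $t$ is diagonalizable, and distinct eigenvalues have distinct absolute values. So $t^rV'$ converges as $r\to\infty$, for every subspace $V'$. By Poincar\'e recurrence, $t$ fixes the support of the measure pointwise. The pointwise stabilizer of the support is thus a non-central normal subgroup, and (b) applies.
\end{proof}

Fix symmetric compact generating neighbourhoods $Q_j$ of $1$ in $L_j$, and let $|\cdot|$ be the word length on $L$ defined by $Q=\prod Q_j$. Let $\mu_j$ be the convolution square of a symmetric probability measure on $L_j$ whose density is continuous, compactly supported, and positive on $Q_j$. Put $\mu=\bigotimes\mu_j$. For real functions on the quotient of $L$ by a discrete subgroup, with its invariant measure $m$, write
\begin{gather*}
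\partial_gf(\omega)=f(g\omega)-f(\omega),\qquad P_jf(\omega)=\int f(g\omega)\,d\mu_j(g),\qquad P=P_1\cdots P_n,\\
\Delta_j=1-P_j,\qquad\Delta=1-P,\qquad\cE(f,u)=\frac12\iint\partial_gf\,\partial_gu\,d\mu(g)\,dm.
\end{gather*}
Set $\cE(f)=\cE(f,f)$, and define $\cE_j$ in the same way from $\mu_j$. We have $\cE(f,u)=\langle\Delta f,u\rangle$ if $f\in L^1$ and $u$ is bounded, and also if $\cE(f)<\infty$ and $u\in L^2$. On $L^2$, the $P_j$ are commuting positive contractions, so $0\le\Delta_j\le\Delta$.

The function $\ell(g)=\|\partial_gf\|_2$ is symmetric and subadditive. Integrating $\ell(g)^2\le2\ell(gh)^2+2\ell(h)^2$ over $h\in Q$ or $h\in Q_j$, first for a generator $g$, we get
\begin{equation}\label{poinc}
\|\partial_gf\|_2^2\le C_g\,\cE(f)\quad(g\in L),\qquad\|\partial_gf\|_2^2\le C_g\,\cE_j(f)\quad(g\in L_j),
\end{equation}
where $C_g$ is locally bounded in $g$. Operators coming from different factors commute. Hence, for $f\in L^2$, $g\in L_i$, $h\in L_j$ and $i\neq j$,
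\begin{equation}\label{bochner}
\|\partial_g\partial_hf\|_2^2\le C_gC_h\langle\Delta_i\Delta_jf,f\rangle\le C_gC_h\|\Delta f\|_2^2,\qquad\|\Delta_jf\|_2\le\|\Delta f\|_2.
\end{equation}

Let $B=L/\Gamma$. The second lemma is a spectral gap at infinity. It is known for Lie groups \cite{Be} and for simple groups over local fields \cite{BeL}; we give a proof covering our setting.

\begin{lem}\label{gap}
There are a compact subset $B_0\subset B$ and $\delta>0$ such that $\cE(w)\ge\delta\|w\|_2^2$ for all $w\in L^2(B)$ vanishing on $B_0$.
\end{lem}
\begin{proof}
We can assume that $B$ is not compact, so $L=\prod_{v\in\cS}\bG(K_v)$. Norm $\prod_{v\in\cS}\mathrm M_N(K_v)$ by the maximum of the operator norms. For $x=g\Gamma$ and $t\in\Z$, let
\[N_t(x)=\{\gamma\in g\Gamma g^{-1}:\|\gamma-1\|<e^{-t}\}.\]
For $t\ge0$, any product of matrices $\gamma-1$ with $\gamma\in N_t(x)$ has norm $<e^{-t}$ and is conjugate to a matrix over $\cO_\cS$. Since $\cO_\cS$ is discrete in $\prod_{v\in\cS}K_v$, there is $t_0$ such that, for $t\ge t_0$, its characteristic polynomial is $X^N$. By Levitzki's theorem on semigroups of nilpotent matrices, all such products of length $N$ then vanish.

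Let $V$ be an irreducible subquotient of $K_1^N$ on which $L_1$ acts nontrivially. Let $V_t(x)\subset V$ be the subspace fixed by $\pr_1N_t(x)$. It increases with $t$, and is nonzero for $t\ge t_0$. By (b), no nontrivial unipotent element acts trivially on $V$. So $V_t(x)\ne V$ if $t\ge t_0$ and $N_t(x)\ne\{1\}$. For fixed $t$, the latter condition holds for all $x$ outside a compact set \cite[Theorem 1.12]{Ra}.

For $g\in L_1$ there is an integer $c$ with $V_{t-c}(gx)\subset gV_t(x)\subset V_{t+c}(gx)$ for all $t,x$. So for each $x$, we have $gV_t(x)=V_t(gx)$ for all but at most $2cN$ values of $t$. If $\nu_x^r$ is the average of the Dirac masses at $V_t(x)$ over $t_0<t\le t_0+r$, it follows that $\|g\nu^r_x-\nu^r_{gx}\|\le4cN/r$.

Suppose that the lemma fails. Then there are unit vectors $w_r$ with $\cE(w_r)\to0$, such that $w_r$ vanishes wherever $V_{t_0+r}(x)=V$. The probability measures $\nu_r=\int\nu_x^r\,w_r(x)^2dm(x)$ are carried by nonzero proper subspaces, and
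\[\|g\nu_r-\nu_r\|\le4cN/r+2\|\partial_gw_r\|_2\to0\]
by \eqref{poinc}. A weak limit contradicts Lemma \ref{furst}.
\end{proof}

We deduce the square integrability of $\Gamma$, which is due to Shalom \cite{Sh}; compare \cite{dlS} for this derivation. Let $d(x)=\min\{|g|:g\Gamma=x\}$, and choose $r$ with $B_0\subset\{d\le r\}$. The functions $\min((d-r)_+,s)$, $s>0$, have bounded energy, so Lemma \ref{gap} gives $d\in L^2(B)$. Choose a Borel section $\sigma:B\to L$ with $|\sigma(x)|=d(x)$, and put $\alpha(g,x)=\sigma(gx)^{-1}g\sigma(x)\in\Gamma$. By (d), for $g$ in any given compact set,
\begin{equation}\label{integrable}
|\alpha(g,x)|_\Gamma\le C(d(x)+1).
\end{equation}

\section{Harmonic functions and coforked subgroups}\label{s_harm}

Let $H\subset\Gamma$ be coforked. Put $E=\Gamma/H$, and let $A\subset E$ be commensurated, infinite, with infinite complement. View $E$ as a subset of $\Omega=L/H$. The measure-preserving Borel bijection $(x,e)\mapsto\sigma(x)e$ identifies $B\times E$ with $\Omega$, and the action reads $g(x,e)=(gx,\alpha(g,x)e)$. Let $a$ be the indicator function of $B\times A$. Since $|A\triangle\gamma A|\le C|\gamma|_\Gamma$, we get from \eqref{integrable}, for $g$ in any given compact set,
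\begin{equation}\label{cut}
\sum_{e\in E}|\partial_ga(x,e)|\le C(d(x)+1).
\end{equation}
Hence $\cE(a)<\infty$, and the affine space $a+L^2(\Omega)$ is stable under $L$ and the $P_j$. It contains no constant function, since $A$ and its complement are infinite.

\begin{lem}\label{vector}
For some $j$, there is a nonzero $L'_j$-invariant vector in $L^2(\Omega)$.
\end{lem}

Shalom's superrigidity for reduced cohomology \cite{Sh} rests on the splitting of a cocycle along the factors. It does not suffice here, because the cocycle defined by $a$ could be a limit of coboundaries. We therefore split a harmonic function of possibly infinite energy, whose truncations have finite energy. This is modelled on the treatment of parabolic ends of K\"ahler manifolds by Napier and Ramachandran \cite{NR}.

\begin{proof}
Assume the contrary, and write $P'_j=\prod_{i\neq j}P_i$. By \eqref{poinc}, $P'_j$ has no nonzero fixed vector in $L^2(\Omega)$, so its powers tend strongly to $0$.

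\smallskip
{\it Step 1: every weak-$*$ cluster point of $(P^ra)_{r\ge 0}$ in $L^\infty(\Omega)$ is constant, and no $\pr_j(H)$ is discrete.}
For $f\in a+L^2$ and $u=\Delta_jf$, we have
\[\cE_j(P_jf)=\cE_j(f)-2\|u\|_2^2+\cE_j(u)\le\cE_j(f).\]
So for $g\in L_j$, the sequence $\partial_gP_j^ra$ is bounded in $L^2$, by \eqref{poinc}. Hence $\partial_gP^ra=(P'_j)^r\partial_gP_j^ra$ tends weakly to $0$. Cluster points of $P^ra$ are therefore invariant under every $L_j$, and so are constant.

If $\pr_j(H)$ is discrete, then, as $\pr_j$ is injective on $H$, the space $L^2(\Omega)$ is a multiple of the regular representation of the non-amenable group $L'_j$. So $\|P\|\le\|P'_j\|<1$ (see \cite[Appendix G]{BHV}). Then $P^ra=a-\sum_{s<r}P^s\Delta a$ converges in $a+L^2$. The limit is constant, which is impossible.

\smallskip
{\it Step 2: almost harmonic functions.}
Let $B_1=\{d\le1\}$, a compact subset of $B$ with nonempty interior. Given $l\ge1$, choose finite subsets $A^+\subset A$ and $A^-\subset E\sm A$ of the same cardinality, with $m(B_1\times A^+)\ge l$, and put
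\[\rho=(\mathbf 1_{B_1\times A^+}-\mathbf 1_{B_1\times A^-})/m(B_1\times A^+).\]
Then $\langle\rho,a\rangle=1$ and $\int\rho=0$. By Step 1, $\langle\rho,P^ra\rangle\le1/2$ for some $r$. Put $f_l=\sum_{s<r}P^s\rho$, a bounded Borel function with compact support. Since $\Delta f_l=\rho-P^r\rho$,
\begin{equation}\label{fl}
\|\Delta f_l\|_1\le4,\qquad\sup|\Delta f_l|\le2/l,\qquad\cE(f_l,a)\ge1/2.
\end{equation}
In particular $\|\Delta f_l\|_2\to0$. Constants $C$ below do not depend on $l$.

\smallskip
{\it Step 3: let $B'\subset B$ and $D\subset L$ be compact. The functions $g\mapsto\partial_gf_l(\omega)$ on $D$, for $l\ge1$ and $\omega$ above $B'$, are uniformly bounded, and are equicontinuous up to an error $4/l$.}
Let $\theta:\R\to[-1,1]$ be nondecreasing. By \eqref{fl}, for every $r$,
\[\iint\partial_hf_l\;\partial_h(\theta\circ f_l)\,d\mu^{*r}(h)\,dm=2\langle(1-P^r)f_l,\theta\circ f_l\rangle\le8r,\]
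and the integrand is nonnegative. Let $D'=(\supp\mu)(D\cup\{1\})$, and choose $r$ such that the density of $\mu^{*r}$ is bounded away from $0$ on $D'D'^{-1}$. The maps $D'\to\Omega$, $g\mapsto g\omega$, preserve measure locally, and their fibres have bounded cardinality for $\omega$ above $B'$. So $\varphi(g)=f_l(g\omega)$ satisfies
\[\int_{D'}\int_{D'}\big(\varphi(g)-\varphi(h)\big)\big(\theta(\varphi(g))-\theta(\varphi(h))\big)\,dg\,dh\le C.\]
Let $t$ be a median of $\varphi$ on $D'$, and take $\theta(s)=\mathrm{sign}(s-t)$. This gives $\int_{D'}|\varphi-t|\le C$. If $p$ is the density of $\mu$, then for $g\in D\cup\{1\}$,
\[\varphi(g)-t=\int_{D'}p(hg^{-1})(\varphi(h)-t)\,dh+\Delta f_l(g\omega).\]
The assertion follows, since $p$ is bounded and uniformly continuous.

\smallskip
{\it Step 4: the limit.}
Let $\omega_0$ be the base point of $\Omega$. By Step 3 and the Arzel\`a--Ascoli argument, we can pass to a subsequence along which $f_l-f_l(\omega_0)$ converges locally uniformly to a continuous function $F$. By \eqref{bochner},
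\begin{equation}\label{splitF}
P_jF=F,\qquad\partial_g\partial_hF=0\quad(g\in L_i,\ h\in L_j,\ i\ne j).
\end{equation}
For $T>0$, let $\theta_T$ be the nearest point projection $\R\to[-T,T]$. If $u_l=\theta_T\circ(f_l-f_l(\omega_0))$, then $\cE(u_l)\le\cE(f_l,u_l)\le4T$. By Fatou's lemma, $F_T=\theta_T\circ F$ has finite energy.

For $g\in L_j$, the function $\partial_gF$ is $L'_j$-invariant by \eqref{splitF}. As $\pr_j(\Gamma)$ is dense, every $L'_j$-orbit in $B$ meets $B_1$. So Step 3 shows that $\sup_\Omega|\partial_gF|$ is finite and locally bounded in $g\in L_j$, and hence in $g\in L$.

\smallskip
{\it Step 5: $F$ is not constant.}
Put $v_l(x,e)=\partial_{\sigma(x)}f_l(e)$ and $v_l^*(x)=\sup_e|v_l(x,e)|$. By Step 3, the $v^*_l$ are uniformly bounded on $B_0$, and $|f_l(\gamma e)-f_l(e)|\le C|\gamma|_\Gamma$ for $\gamma\in\Gamma$, $e\in E$. With \eqref{integrable}, this gives, for $g\in\supp\mu$,
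\begin{equation}\label{compare}
|\partial_gf_l(x,e)-\partial_gv_l(x,e)|=|f_l(\alpha(g,x)e)-f_l(e)|\le C(d(x)+1).
\end{equation}
Integrating in $g$ and using \eqref{fl}, we get $v_l^*\le Pv_l^*+C(d+1)$. So the bounded function $w_l=v^*_l\mathbf 1_{B\sm B_0}$ satisfies $\Delta w_l\le C(d+1)$. By Lemma \ref{gap}, $\delta\|w_l\|_2^2\le C\|d+1\|_2\|w_l\|_2$. Hence $(v_l^*)$ is bounded in $L^2(B)$.

By \eqref{compare}, the functions $(g,x)\mapsto\sup_e|\partial_gf_l(x,e)|$ are then bounded in $L^2(\mu\otimes m)$. By \eqref{cut} and the Cauchy--Schwarz inequality, for $r$ large, the region $\{d(x)>r\}$ contributes at most $1/4$ to $\cE(f_l,a)$, for all $l$. For $d(x)\le r$ and $g\in\supp\mu$, the cocycle $\alpha(g,x)$ takes finitely many values. So in this region, $\partial_ga$ vanishes outside a fixed compact subset of $\Omega$. If $F$ were constant, the contribution of this region would tend to $0$, contradicting $\cE(f_l,a)\ge1/2$.

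\smallskip
{\it Step 6: conclusion.}
After renumbering, $F$ is not $L_1$-invariant. Write $L'=L'_1$ and $\mu'=\bigotimes_{j\neq1}\mu_j$. Let $M$ be the closure of $\pr_1(H)$, and $\pi:\Omega\to L_1/M$ the projection. Continuous $L'$-invariant functions on $\Omega$, such as $\partial_gF$ for $g\in L_1$, factor through $\pi$. If $M=L_1$, then $g\mapsto\partial_gF$ is a nonzero homomorphism $L_1\to\R$, which (b) forbids. By Step 1, $M$ is not discrete. So, by (c), $L_1/M$ has no nonzero finite invariant measure. We reach a contradiction by constructing one, namely the flux of $F$ in the direction of $L'$.

Choose $g_0\in L_1$ and $\eta>0$ such that $O=\{|\partial_{g_0}F|>\eta\}$ is nonempty. On $O\cap\{|F|\le T\}$ we have $\partial_{g_0}F=\partial_{g_0}F_{T'}$, where $T'=T+\sup|\partial_{g_0}F|$. The latter function is in $L^2$ by \eqref{poinc}, so $O\cap\{|F|\le T\}$ has finite measure. This has two consequences. First, $F$ is not $L'$-invariant, as otherwise the indicator function of this set would be a nonzero invariant vector for large $T$. Second, $O$ is the inverse image of an open subset of $L_1/M$, and translating $F$ changes it by a bounded function. Therefore
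\begin{equation}\label{slab}
m\big(\pi^{-1}(D)\cap\{|F|\le T\}\big)<\infty\quad\text{for all $T$ and all compact }D\subset L_1/M.
\end{equation}

Call a bounded Borel function $u$ on $\Omega$ a {\bf step} if, for some $T$, it equals $1$ on $\{F>T\}$ and $0$ on $\{F<-T\}$. For a step $u$ and $\psi\in C_c(L_1/M)$, put
\[\nu(\psi)=\iint(\psi\circ\pi)\;\partial_hF\;\partial_hu\;d\mu'(h)\,dm.\]
The integral converges by \eqref{slab}. It does not depend on $u$. Indeed, if $w$ is a difference of two steps, then $(\psi\circ\pi)w\in L^1$, and since $\mu'$ is symmetric and $\psi\circ\pi$ is $L'$-invariant, the corresponding integral is $2\langle(\psi\circ\pi)w,F-P'_1F\rangle=0$. The set of steps and the functions $\partial_hF$, $h\in L'$, are $L_1$-invariant, so $\nu$ is $L_1$-invariant.

Taking $u=\theta\circ F$ with $\theta$ nondecreasing, we see that $\nu$ is a positive measure. Taking $\theta$ continuous and strictly increasing on a large interval, we see that $\nu\neq0$, because $F$ is not $L'$-invariant. Finally, let $\theta$ be the projection onto $[0,1]$, and $T=1+\sup_{h\in\supp\mu'}\sup|\partial_hF|$. Then $0\le\partial_hF\,\partial_hu\le(\partial_hF_T)^2$ for $h\in\supp\mu'$, so $\nu$ is finite by \eqref{poinc}. This is the desired contradiction.
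\end{proof}

\begin{proof}[Proof of Theorem \ref{coforked}]
Say that Lemma \ref{vector} holds with $j=1$, and define $L'$, $M$ and $\pi$ as in Step 6. After convolution and translation, we can assume that the invariant vector is a continuous function not vanishing at $\omega_0$. So the base point of $L_1/M$ has a neighbourhood $U'$ with $m(\pi^{-1}(U'))<\infty$. Choose an open neighbourhood $U$ of this base point, and an open neighbourhood $V$ of $1$ in $L$ that injects into $B$, such that $\pr_1(V)U\subset U'$.

The sets $Ve$, for $e\in E\cap\pi^{-1}(U)$, are disjoint subsets of $\pi^{-1}(U')$ with the same positive measure. So $E\cap\pi^{-1}(U)$ is finite. In particular, $H$ has finite index in $\Gamma\cap\pr_1^{-1}(M)$, and so $M\ne L_1$. Since $\pi(E)$ is dense, $U$ is finite, and so $M$ is open. By (b), $L_1$ is non-archimedean and $M$ is compact.

Suppose that $L_1$ has rank $\ge2$, and hence Property~T. Its isometric action on $a+L^2(\Omega)$ is continuous, since the orbit map of $Pa$ is, so it fixes a point $f$ \cite{BHV}. For $h\in L'$, the vector $\partial_hf\in L^2(\Omega)$ is $L_1$-invariant. But $H$ embeds discretely in $L'$, so $L^2(\Omega)$ is a multiple of the regular representation of $L_1$, and $\partial_hf=0$. Then $f$ is constant, which is impossible.
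\end{proof}

\section{The proof for lattices}\label{s_lat}

\begin{prop}\label{notas}
In a higher rank $\cS$-arithmetic group $\Gamma$, no coforked subgroup is amenably separable.
\end{prop}
\begin{proof}
Let $H$ be coforked, and apply Theorem \ref{coforked}, say with $j=1$. The subgroup $H$ is a lattice in $M\times L'_1$, so it is non-amenable. It is commensurable with all its conjugates in $\Gamma$, since $M$ is compact and open. From now on we view $\Gamma$ as a dense subgroup of $L_1$.

The group $L_1$ acts properly on its locally finite Bruhat--Tits tree $\mathcal T$. It is transitive on the boundary $\partial\mathcal T=(\bG/\mathbf P)(K_1)$, where $\mathbf P$ is a minimal parabolic $K_1$-subgroup. Embed $\bG/\mathbf P$ equivariantly in the projective space of a rational representation $V$. Let $\mathcal Q$ be the space of quadratic forms on $V$, modulo those vanishing on $\partial\mathcal T$. Let $\cK$ be the set of nonzero subspaces of $\mathcal Q$ whose elements have a common zero in $\partial\mathcal T$. This is a nonempty compact $L_1$-space, and it has no fixed point, by transitivity on $\partial\mathcal T$. By Lemma \ref{furst} and density, it has no $\Gamma$-invariant probability measure.

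By compactness, there are a finite subset $S\subset\Gamma$ and $\eps>0$ such that no probability measure $\nu$ on $\cK$ satisfies $\|s\nu-\nu\|\le\eps$ for all $s\in S$. As $H$ is non-amenable, after decreasing $\eps$ we can also find a finite subset $T\subset H$ such that the trivial subgroup is not $(T,\eps)$-coamenable in $H$. Then neither is any finite subgroup, since measures lift from the quotient by a finite subgroup. Suppose that $\Lambda$ is as in Definition \ref{d_as} for these data. Then $H_\Lambda=H\cap\Lambda$ is infinite.

We next use an argument of Caprace, Kropholler, Reid and Wilson \cite{CKRW}. Let $\Sigma\ni1$ be a finite symmetric generating subset of $\Lambda$. The subgroup $H_0=\bigcap_{s\in\Sigma}sH_\Lambda s^{-1}$ is separable in $\Lambda$ and has finite index in $H_\Lambda$. So there is a finite index normal subgroup $\Lambda'$ of $\Lambda$ such that $J=\Lambda'\cap H_\Lambda$ is contained in $H_0$. For $s\in\Sigma$ we then have $s^{-1}Js\subset\Lambda'\cap H_\Lambda=J$. Thus $J$ is an infinite normal subgroup of $\Lambda$, contained in $M$.

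We claim that $\Lambda$ preserves a probability measure $\nu_0$ on $\cK$. This is clear if $\Lambda$ has compact closure in $L_1$. Otherwise, the subtree fixed by $J$ is nonempty and $\Lambda$-invariant, hence unbounded, so $J$ fixes a point of $\partial\mathcal T$. Let $\mathcal Q_J\subset\mathcal Q$ be the $\Lambda$-invariant subspace of forms vanishing at all $J$-fixed points of $\partial\mathcal T$. Take a non-central element $\gamma\in J$; it acts nontrivially on $\partial\mathcal T$, by (b). The coordinates of $v\mapsto v\wedge\gamma v$ belong to $\mathcal Q_J$, and are not all zero in $\mathcal Q$. So $\mathcal Q_J$ is a point of $\cK$ fixed by $\Lambda$, which proves the claim.

Finally, let $p$ be a probability measure on $\Gamma/\Lambda$ with $\|sp-p\|_1\le\eps$ for all $s\in S$. Then $\nu=\sum_{\gamma\Lambda}p(\gamma\Lambda)\,\gamma\nu_0$ contradicts the choice of $(S,\eps)$.
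\end{proof}

\begin{proof}[Proof of Theorem \ref{lattices}]
By the arithmeticity theorem (\cite[Ch.~IX]{Ma}, with \cite{Ve,Ra2} in positive characteristic), some finite index subgroup $\Gamma_0$ of $\Gamma$ is a quotient of a higher rank $\cS$-arithmetic group. The latter is finitely generated, so by Proposition \ref{notas} it satisfies the hypothesis of Theorem \ref{main}. Given a birational action of $\Gamma$ on $X$, form $\hat X$ as in \S\ref{s_concepts}. By Theorem \ref{core}, $\Gamma_0$ preserves a nonempty open subset of $\hat X$ that is a variety. The intersection of its finitely many $\Gamma$-translates is a $\Gamma$-invariant dense open subvariety.
\end{proof}

\section{The example}\label{s_ex}

\begin{proof}[Proof of Theorem \ref{example}]
Call the three generators $c$, $e$, $\tau$, in the given order, and let $G$ be the group they generate. The elementary matrices of $\SL_3(\Z)$ satisfy $e_{ik}=[e_{ij},e_{jk}]$ for distinct $i,j,k$. So $\SL_3(\Z)$ is generated by the three conjugates of any elementary matrix under cyclic permutations of the coordinates. In particular, $G$ contains the monomial copy of $\SL_3(\Z)$, in which $e=e_{12}$.

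For $f\in\bfk(x,y)$, write $u_f(x,y,z)=(x,y,z+f)$ and, if $f\neq0$, $d_f(x,y,z)=(x,y,fz)$. Then $d_fu_hd_f^{-1}=u_{fh}$. The group $G$ contains $u_1$, $d_x$, $d_y$ and $d_{x-1}=\tau d_x\tau^{-1}$. Conjugating the latter by the monomial action of $\SL_2(\Z)$ on $(x,y)$, we see that $G$ contains $d_{x^ay^b-1}$ for all coprime integers $a,b$. Let $D\subset\bfk(x,y)^\times$ be the subgroup generated by $x$, $y$ and all these $x^ay^b-1$. The additive group $R$ generated by $D$ is a ring, and $u_f\in G$ for all $f\in R$.

The ring $R$ has no homomorphism to a finite field. Indeed, $x$ and $y$ would map to powers $\zeta^r,\zeta^s$ ($r,s\ge1$) of a generator $\zeta$ of the multiplicative group. For $(a,b)=(s,-r)/\gcd(r,s)$, the unit $x^ay^b-1$ would then map to $0$.

Let $\phi$ be a homomorphism from $G$ to a finite group. The set $I=\{f\in R:\phi(u_f)=1\}$ is an additive subgroup of finite index. It is stable under multiplication by $D$, so it is an ideal. By the previous paragraph $I=R$. So $\phi(u_1)=1$, and hence $\phi(\tau)=1$. Also $\phi(u_x)=1$. The conjugates of $u_x$ under powers of $c$ generate the image of the linear action of $\SL_3(\Z)$, which contains $c$; thus $\phi(c)=1$.

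In the monomial copy of $\SL_3(\Z)$, the elements $e_{12}$, $e_{23}$, $e_{31}$ therefore have the same image. So $\phi$ kills their commutators $e_{13}$ and $e_{32}$, and hence also $e=[e_{13},e_{32}]$. Thus $\phi$ is trivial.

The only separable subgroup of $G$ is then $G$ itself, which is not coforked. Finally, finitely generated groups of automorphisms of varieties are residually finite \cite{BL}, so the action of $G$ is not regularizable.
\end{proof}

\end{document}
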